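# Derived equivalence classes of blocks of cyclotomic q-Schur algebras and Ariki–Koike algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over $\mathbb C$ and for $q\neq\pm1$, we classify up to derived equivalence all blocks of cyclotomic $q$-Schur algebras and of categories $\mathcal O$ of cyclotomic rational Cherednik algebras. The same combinatorial invariant classifies the blocks of Ariki–Koike algebras with pairwise distinct parameters. For these algebras this solves a problem stated by Li and Qi. There is no restriction on rank, level or weight, and equivalences are not assumed to respect any grading.

## 1. Introduction

All algebras and equivalences are over $\mathbb C$. Let $\mathcal H_d(q,Q)$ be the Ariki–Koike algebra with nonzero parameters $q\ne\pm1$ and $Q_1,\dots,Q_r$. A *Hecke block* is a block of such an algebra. A *Schur block* is a block of the associated cyclotomic $q$-Schur algebra, or of category $\mathcal O$ for a rational Cherednik algebra of $G(r,1,d)$ with this Hecke algebra.

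Let $I$ be the graph with vertices $Q_jq^m$ ($m\in\mathbb Z$) and an edge from each $x$ to $qx$. Let $W$ be its Weyl group, and put $\Lambda=\sum_j\Lambda_{Q_j}=\sum_i w_i\Lambda_i$. Blocks of both kinds are labelled by the residue contents $\beta=\sum_i v_i\alpha_i$ of $r$-partitions [LM].

### Previous results

Chuang and Rouquier [CR] proved that blocks whose weights $\Lambda-\beta$ are $W$-conjugate are derived equivalent. For $r=1$ and fixed $q$ this gives the classification.

Li and Qi [LQ] showed that for higher $r$ blocks of the same weight need not be derived equivalent, and that derived equivalent blocks need not be $W$-conjugate. They classified the representation-finite Hecke blocks, and stated as open the problem of finding a necessary and sufficient condition for derived equivalence [LQ, §6]. Ariki, Song and Wang [ASW] determined the tame blocks. Morita equivalences within a $W$-orbit are studied in [LT, CT].

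Further derived equivalences of Schur blocks were constructed in [GL, We]. The closest classification is that of Coulembier and Mazorchuk [CoM], for blocks of the ordinary BGG category $\mathcal O$ in type A and equivalences preserving the Koszul grading. I know of no earlier general criterion for wild blocks of higher level.

### The invariant

A *datum* $D=(\Gamma,w,v)$ consists of a graph $\Gamma$, which is a finite path or a cycle of length $e\geq3$, and integers $w_i\ge0$, $v_i\ge1$ on its vertices, such that $w\neq0$ and
$$2v_i\le w_i+\sum_{i'\sim i}v_{i'}\qquad\text{for all }i.$$
Data are taken up to graph isomorphism. The *level* of $D$ is $\sum w_i$. Summing the inequalities shows that a path datum has level at least $2$. Write $P(w_1,\dots,w_\ell)$ and $C(w_0,\dots,w_{e-1})$ for the path and cycle data with all $v_i=1$.

The **normal form** of a block is the multiset of data obtained as follows.

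1. Replace $\Lambda-\beta$ by its dominant $W$-conjugate.
2. Restrict $w$ and $v$ to each connected component of $\{i:v_i>0\}$.
3. For $a\geq1$ make the following replacements, omitting $P(a)$ if $a=1$:
$$C(a,0,\dots,0)\ \rightsquigarrow\ P(a),\ P(1,0^{e-3},1);\qquad C(a,1,0,\dots,0)\ \rightsquigarrow\ P(a,1,0^{e-3},1).$$

A datum is *prime* if it is not one of the cycle data replaced in step 3. In both theorems below, the two blocks may have different $d,r,q,Q$.

**Theorem A.** *Two Schur blocks are derived equivalent if and only if they have the same normal form.*

**Theorem B.** *Two Hecke blocks with the same normal form are derived equivalent. Conversely, let $B$ be a Hecke block whose parameters $Q_j$ are pairwise distinct, or more generally whose normal form has all $w_i\le1$. Then every Hecke block derived equivalent to $B$ has the same normal form as $B$.*

For example, let $q$ have order $3$. Then the block $\beta=\delta$ of $\mathcal H_3(q;1,q)$ is derived equivalent to a block of level three whose Hecke parameter is not a root of unity.

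We also obtain a converse to the Chuang–Rouquier theorem. A block is *non-core* if one of its multipartitions has a removable rim $e$-hook [Fa].

**Corollary C.** *Let $q$ have order $e\ge3$ and let the $Q_j$ be distinct powers of $q$. Two non-core Hecke blocks $\beta,\beta'$ with these parameters are derived equivalent if and only if $\Lambda-\beta'\in W(\Lambda-\sigma\beta)$ for a symmetry $\sigma$ of the $e$-gon fixing $\Lambda$.*

The paper does not treat $q=-1$ or positive characteristic. It also leaves open the converse in Theorem B when both normal forms have some $w_i\geq2$.

The main work is to show that there are no further equivalences. We prove that the centre of the generic graded deformation of a block determines the normal form (§§4–5). We then show that this centre is a derived invariant, because the deformation accounts for all of $HH^2$ in the lowest degree (§§6–7).

## 2. Results used from the literature

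Suppose $I=\mathbb Z/e$ and $\Lambda=\sum_j\Lambda_{s_j}$ with $s_j\in\mathbb Z$. The box in row $a$ and column $a'$ of component $j$ of a multipartition $\lambda$ has *position* $p=s_j+a'-a$, *residue* $p\bmod e$, and *content* $b_j+pt$. Here $b_1,\dots,b_r,t$ are variables of degree $2$.

Component $j$ has the set of beads $B_j=\{s_j+\lambda^{(j)}_a-a:a\geq1\}$. Adding a box in position $p$ moves a bead from $p-1$ to $p$. Splitting each $B_j$ by residue gives an $r\times e$ array of runners.

Let $\omega(\lambda)$ be the sum of the $e$-weights of the components. Its maximum on a block is $W$-invariant, and
$$\max\omega=\min_i v_i\qquad\text{if }\Lambda-\beta\text{ is dominant}.\tag{2.1}$$
Indeed, a rim $e$-hook has residue content $\delta=\sum\alpha_i$, and every dominant weight $\le\Lambda$ is a weight of $V(\Lambda)$ [Kac, Prop. 12.5].

**(K1)** [We] For each generic weighting $\vartheta$ there is a finite-dimensional graded algebra $T=T^\vartheta_{\Lambda,\beta}$, the steadied quotient of a weighted KLR algebra. It is cellular and quasi-hereditary. Up to Morita equivalence these algebras are the Schur blocks, and each is a block of category $\mathcal O$. There is an idempotent $\varepsilon$ such that $A=\varepsilon T\varepsilon$ is the cyclotomic KLR algebra, that is, the Hecke block [BK]. The algebra $A$ is symmetric, multiplication by $\varepsilon$ is the KZ functor, and $T=\operatorname{End}_A(\varepsilon T)$. In particular $Z(T)=Z(A)$.

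**(K2)** [We, §4] $T$ has a graded cellular deformation $\tilde T$, free over $\mathbb C[b_1,\dots,b_r,t]$. The sum $P_{i,m}$ of the $m$-th powers of the dots on the strands labelled $i$ is central. It acts on the cell module $\lambda$ by
$$P_{i,m}(\lambda)=\sum_{\square\in\lambda\text{ of residue }i}\operatorname{content}(\square)^m.\tag{2.2}$$
The algebra $\tilde A=\varepsilon\tilde T\varepsilon$ is the deformed cyclotomic KLR algebra. The $b_j$ enter its relations only through the cyclotomic polynomials $\prod_{s_j\equiv i}(y-b_j-s_jt)$.

**(K3)** The derived equivalence class of $T$ does not depend on $\vartheta$ and is unchanged by automorphisms of $I$ ([We, Thm. B], [GL]; reflections use Ringel duality [GGOR, §4.1]). It is also unchanged by the action of $W$ on $\Lambda-\beta$, through graded equivalences [CR, We].

**(K4)** ([We, Thm. C], [SVV, RSVV]) $T$ is graded Morita equivalent to a Koszul algebra. For $r\ge2$, its Koszul dual is Morita equivalent to the algebra of the same kind attached to the level–rank dual block. That block has graph $\mathbb Z/r$ and level $e$. Its multipartitions are obtained by transposing the array of runners, up to conventions that do not affect $\omega$. Facts (K1) and (K3) also hold for the graph $\mathbb Z/2$.

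**(K5)** [HMSW, Thm. A(3)] For every $e\geq2$, the centre $Z(A)$ is generated by the $P_{i,m}$.

**(K6)** [CM] For $r=1$, a Rouquier Schur block of weight $n$ is Morita equivalent to $S\wr\mathfrak S_n$, where $S$ is a Schur block of weight one. The Koszul dual of $S$ is the Auslander algebra of $\mathbb C[x]/(x^e)$, with $\deg x=2$.

Koszul gradings are unique up to isomorphism [BGS, §2.5], so the Morita equivalences in (K4) and (K6) can be taken to be graded.

## 3. Construction of the equivalences

Let $D$ be a prime datum of level $r$.

- If $\Gamma$ is a cycle, identify it with $\mathbb Z/e$, and put $n=\min v_i$.
- If $\Gamma$ is a path, identify it with $\{1,\dots,\ell\}\subset\mathbb Z/(\ell+2)$, take $s_j\in[1,\ell]$, and put $n=0$.

Let $T(D)$ and $A(D)$ be the resulting algebras of (K1). If $r=1$, so that $n\geq2$, we use instead a Rouquier block of weight $n$, which lies in the same $W$-orbit. For a multiset $\mathbf D$ of primes, $T(\mathbf D)$ and $A(\mathbf D)$ denote the tensor products.

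**Proposition 3.1.** *A Schur block with normal form $\mathbf D$ is derived equivalent to $T(\mathbf D)$. A Hecke block with normal form $\mathbf D$ is derived equivalent to $A(\mathbf D)$.*

*Proof.* Consider a Schur block. By (K3) we may assume that $\Lambda-\beta$ is dominant. In the relations of $T$, strands labelled in different components of the support of $\beta$ cross freely. Red strands labelled outside the support interact with nothing. So $T$ is Morita equivalent to the tensor product of the algebras of the data in step 2. By (K3), only step 3 needs justification.

Suppose all $v_i=1$. Following [CB], form a graph $G$ by adding a vertex $\infty$ joined to each $i$ by $w_i$ edges. An idempotent of the weighted KLR algebra is a choice of positions $x_i\in\mathbb R$ for the strands. Put $x_\infty=0$. Up to isomorphism, the idempotent depends only on its chamber in a generic arrangement of hyperplanes $x_i-x_{i'}=\vartheta_g$, one for each edge $g=ii'$ of $G$.

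Since no label is repeated, the relations say the following.

- The dots $y_i$ are central.
- Crossings of different hyperplanes commute.
- Crossing the hyperplane of $g=ii'$ and returning gives $\pm(y_i-y_{i'})$, where $y_\infty=0$. The sign can be absorbed into the generators.

The steadied quotient kills the chambers in which a nonempty set of strands can move off to $-\infty$. These are the chambers on which $\sum x_i$ is unbounded below: if $z$ is a recession direction, so is minus the indicator vector of $\{i:z_i<0\}$.

This is the presentation of the algebra $A(V,\eta,\xi)$ of Braden, Licata, Proudfoot and Webster, for the subspace $V=\{(x_i-x_{i'})_g\}$ of $\mathbb R^{\text{edges}}$. Its derived equivalence class depends only on $V$ [BLPW, §6]. Hence it depends only on $G$, and not on which vertex is called $\infty$. Letting the vertex $0$ of $C(a,0,\dots,0)$ or $C(a,1,0,\dots,0)$ play the role of $\infty$ gives exactly step 3. For $a=1$ the omitted factor is $\mathbb C$.

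Finally, a derived equivalence between endomorphism algebras of generators over symmetric algebras implies one between the symmetric algebras [FHK, Derived Restriction Theorem]. With (K1), this gives the statement for Hecke blocks. ∎

## 4. The ring of a prime datum

Fix a prime $D$, and let $M$ be the set of multipartitions in its block. Let $U$ be the space of $(b_1,\dots,b_r,t)$ with $\sum b_j=0$, where we also impose $t=0$ if $\Gamma$ is a path. Put $Y=U^*$. Its dimension is $r$ for a cycle and $r-1$ for a path.

Let $\mathsf Z(D)\subset\mathbb C[U]^M$ be the graded $\mathbb C[U]$-subalgebra generated by the functions (2.2). Shifting a charge $s_j$ by a multiple of $e$ only changes coordinates. The evaluations $\chi_\lambda$ ($\lambda\in M$) are distinct, and they are all the $\mathbb C[U]$-algebra maps $\mathsf Z(D)\to\mathbb C[U]$. Put
$$X=\bigoplus_{i\in\Gamma}\mathbb C\alpha_i,\qquad \operatorname{ct}(\lambda)=\sum_i\alpha_i\otimes P_{i,1}(\lambda)\in X\otimes Y,\qquad \alpha_{p,p'}=\alpha_{p+1}+\dots+\alpha_{p'}\quad(p<p').$$

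For $0\ne\gamma\in Y$, congruence of the $\chi_\lambda$ modulo $\gamma$ divides $M$ into *$\gamma$-classes*. We call $\gamma$, taken up to a scalar, a *wall* if some class is nontrivial, meaning that it has more than one element.

A *relation* of a class $K$ is a real vector $(a_\lambda)_{\lambda\in K}$ with $\sum a_\lambda\chi_\lambda\equiv0\pmod{\gamma^2}$. For $\lambda,\nu\in K$ the map $(\chi_\lambda-\chi_\nu)/\gamma$ is a derivation modulo $\gamma$. So it suffices to test a relation on $1$ and the $P_{i,m}$.

We call $K$ a *hypersimplex of type $\{x,y\}$*, where $x,y\geq1$, if its relations are the affine relations among the indicator vectors of the $x$-subsets of an $(x+y)$-set. The relations then determine $\{x,y\}$, through the dimension and the cardinality. They also determine the *edges*, which are the edges of the convex hull. These join subsets differing by one exchange. We call $|x-y|$ the *gap*.

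**Lemma 4.1.** *Every wall other than $t$ has the form $\gamma_{jj'k}=b_j-b_{j'}+ket$, with $k=0$ for a path. Given $\lambda$, let $\Sigma$ be the symmetric difference of $B_j-ke$ and $B_{j'}$, with $x$ elements from the first set and $y$ from the second.*

*The $\gamma_{jj'k}$-class of $\lambda$ is nontrivial exactly when $x,y\geq1$. It is then a hypersimplex of type $\{x,y\}$ and gap $|s_j-s_{j'}-ke|$. The differences of $\operatorname{ct}$ along its edges are the $\pm\alpha_{p,p'}\otimes\gamma_{jj'k}$ for all $p<p'$ in $\Sigma$.*

*Proof.* Two multipartitions are congruent modulo $\gamma$ exactly when they have the same multiset of pairs (residue, content mod $\gamma$). Unless $\gamma$ is proportional to $t$ or to some $\gamma_{jj'k}$, such a pair determines the component and position of the box. This proves the first claim.

Modulo $\gamma=\gamma_{jj'k}$, the only identification is between position $p+ke$ in component $j$ and position $p$ in component $j'$. So congruence means that the other components agree and the multiset union of $B_j-ke$ and $B_{j'}$ is the same. The class therefore corresponds to the $x$-subsets of $\Sigma$, and $x-y=s_j-ke-s_{j'}$.

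Let $n_p$ count the boxes of component $j$ in position $p+ke$. Within a class,
$$(\chi_\lambda-\chi_\nu)(P_{i,m})\equiv m\gamma\sum_{p\equiv i}\big(n_p(\lambda)-n_p(\nu)\big)(b_{j'}+pt)^{m-1}\pmod{\gamma^2}.$$
By Vandermonde's determinant, the relations are the affine relations among the vectors $(n_p)$, or equivalently among the indicator vectors of $B_j$. Exchanging $p$ and $p'$ transfers a rim hook of residue content $\alpha_{p,p'}$ between the two components. This gives the last claim. ∎

Call these walls *real*. Let $\Phi\subset X$ be the set of all $\pm\alpha_{p,p'}$ arising from edges on real walls. Write $\beta_j$ for the residue content of component $j$.

**Lemma 4.2.** *Let $\Gamma$ be a cycle.*

(a) *If $n\ge2$, some nontrivial $t$-class is not a hypersimplex, and the differences of $\operatorname{ct}$ on it span $X\otimes t$.*

(b) *If $n=1$, every nontrivial $t$-class has type $\{1,e-1\}$, so has gap $e-2$. Its nonzero differences of $\operatorname{ct}$ are the $\alpha\otimes et$, where $\alpha$ runs over a root subsystem of type $A_{e-1}$. The hyperplane of $X$ spanned by this subsystem determines, and is determined by, the charge mod $e$ and the $e$-core of the unique component of $e$-weight one.*

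*Proof.* Congruence modulo $t$ means that all $\beta_j$ agree, that is, all components have the same $e$-cores and $e$-weights. Among members of a class differing only in component $j$, the difference of $P_{i,m}$ is $mb_j^{m-1}$ times that of $P_{i,1}$, modulo $t^2$. So their relations are the affine relations among their values of $\operatorname{ct}$.

Moving a bead of component $j$ from $p$ to $p+e$ adds to $\operatorname{ct}$ a vector $h_p$, and
$$h_{p'}-h_p=\alpha_{p,p'}\otimes et.$$
For $n=1$, the members of a class arise by moving the last bead on one of the $e$ runners of the core. The hyperplane records the positions of these beads up to a common translation by $e\mathbb Z$. This gives (b).

For $n\ge2$, take a class in which one component has $e$-weight $n$. Let $p,p'$ be the last beads on two runners of its core, and put $n-2$ hooks on a third runner. The remaining two hooks can contribute $h_p+h_{p\pm e}$, $h_{p'}+h_{p'\pm e}$ or $h_p+h_{p'}$. As $p,p'$ vary, the differences span $X\otimes t$. Moreover $h_p+h_{p'}$ is the midpoint of $h_p+h_{p+e}$ and $h_{p'}+h_{p'-e}$. Three distinct $0/1$ vectors satisfy no such relation. ∎

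### Paths

For a path, all boxes have positions in $[1,\ell]$. Record the sets $B_j\cap[0,\ell]$ as the rows of a $0/1$ matrix $N$. Then $M$ is the set of all $0/1$ matrices with row sums $s_j$ and column sums
$$\mu_c=\#\{j:s_j>c\}+v_c-v_{c+1}\qquad(0\le c\le\ell,\ v_0=v_{\ell+1}=0).$$
Dominance says that $\mu_0\ge\dots\ge\mu_\ell$. The next lemma is a form of Ryser's classical analysis of such matrices.

**Lemma 4.3.** *No entry of $N$ is constant on $M$. Any two rows, and any two columns, are non-nested in some $N\in M$. Hence every $b_j-b_{j'}$ is a wall, and $\Phi$ is the whole root system $A_\ell$.*

*Proof.* Given $N$, draw an arc from row $j$ to column $c$ if $N_{jc}=0$, and the opposite arc otherwise. For a set $J$ of rows and a set $C$ of columns, the number of arcs leaving $J\cup C^c$ is
$$|J||C|+\sum_{j\notin J}s_j-\sum_{c\in C}\mu_c.$$
If $1\le|C|\le\ell$, this is at least $\sum_j\min(s_j,|C|)-\sum_{c<|C|}\mu_c=v_{|C|}>0$. In the other cases it is positive unless $J\cup C^c$ is empty or everything, because $1\le s_j\le\ell$.

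So the digraph is strongly connected. Every arc lies on a directed cycle, and reversing that cycle preserves all row and column sums. Thus no entry is constant.

Let $s_j\le s_{j'}$. Reversing a directed path from $j'$ to $j$ gives a matrix in which these rows have sums $s_j-1$ and $s_{j'}+1$. Some column has $0$ in row $j$ and $1$ in row $j'$. Exchanging these two entries gives an element of $M$ with $B_j\not\subset B_{j'}$. Since $s_j\le s_{j'}$, the two rows are non-nested. Columns are treated in the same way. Now apply Lemma 4.1. ∎

### Cycles

For a cycle, define an integer $r\times e$ matrix $N=N(\lambda)$ as follows: the $e$-core of component $j$ has its beads at $c+em$ with $m<N_{jc}$, for $0\le c<e$. Row $N_j$ has sum $s_j$.

Identify $X/\mathbb C\delta$ with the sum-zero vectors in $\mathbb C^e$ by $\alpha_i\mapsto\epsilon_i-\epsilon_{i-1}$. Then $\beta_j\bmod\delta$ equals $N_j$ up to a constant. So the column sums are constant on $M$, and differences of $\operatorname{ct}$ modulo $t$ and $\delta$ are differences of the matrices $N$.

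The core of component $j$ has size $\sum_c\big(cN_{jc}+e\binom{N_{jc}}2\big)$, up to a constant depending on $s_j$. Fix a matrix $N^0$ with $\omega=n$, which exists by (2.1). Then
$$\omega=n-\tfrac12\big(\|N\|^2-\|N^0\|^2\big).\tag{4.1}$$
Every integer matrix with the right row and column sums and $\omega\geq0$ occurs in $M$, with every distribution of $\omega$ rim hooks.

Put $v^0=v-(n,\dots,n)$. The components of its support are path data. The matrices with $\omega=n$ correspond to the multipartitions of residue content $\beta-n\delta$. Let $K_{jj'}$ be the set of $k$ for which $\gamma_{jj'k}$ is a wall.

**Lemma 4.4.** *Let $D$ be a prime cycle datum with $r\geq2$.*

(a) *If $|s_j-s_{j'}-ke|<e$, then $k\in K_{jj'}$. If all $v_i=1$, there are no other real walls.*

(b) *If $n\geq2$, or if $s_j,s_{j'}$ lie in the same component of the support of $v^0$, then $|K_{jj'}|\ge3$.*

(c) *$\Phi$ contains $\delta,2\delta,\dots,n\delta$, and its image modulo $\delta$ contains every root of $A_{e-1}$.*

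(d) *The differences of the matrices $N(\lambda)$ span the space of matrices with zero row and column sums.*

*Proof.* Put $f=N^0_j-N^0_{j'}$. We claim that
$$\min f-n+1\le k\le\max f+n-1\ \Longrightarrow\ k\in K_{jj'}.$$
On runner $c$, the set $B_j-ke$ has $f_c-k$ more beads than $B_{j'}$. So $x,y\geq1$ if $\min f<k<\max f$. If $\max f\le k\le\max f+n-1$, choose a runner where $f$ is maximal and move the last bead of component $j$ forward $n$ steps. Then $y\ge x\ge1$. The remaining case is symmetric.

The mean of $f$ is $(s_j-s_{j'})/e$, so the claim gives the first part of (a). A wall of gap $g$ has $|\Sigma|\ge g+2$ on a nontrivial class, so it transfers a rim hook of length at least $g+1$. If there are only $e$ boxes, then $g<e$. This finishes (a).

Part (b) follows from the claim. In its second case, use Lemma 4.3 to choose $N^0$ with $\max f-\min f\geq2$.

If $n=1$, primality implies that $v^0\neq0$ or that the charges are not all congruent. So in this case we can and do choose $N^0,j,j'$ with $f$ non-constant.

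For (c), fix a runner $c$, take $k=f_c$, and let $1\le h\le n$. In component $j$, move the last bead of runner $c$ forward $h$ steps, and that of another runner $c'$ forward $n-h$ steps. Then $\Sigma$ contains two points at distance $he$, one from each side. So the class is nontrivial and $h\delta\in\Phi$. Also $\Sigma$ meets every runner on which $f\ne f_c$, and it meets $c'$ if $h<n$. Since $n\geq2$ or $f$ is non-constant, we can make $\Sigma$ meet any two given runners. This proves (c).

For (d), let $E=\alpha\otimes\gamma$, with $\alpha$ a root of $A_{e-1}$ and $\gamma$ a root of $A_{r-1}$. By (4.1), one of $N^0\pm E$ occurs if $n\geq2$ or $\langle N^0,E\rangle\neq0$. This settles $n\geq2$.

If $n=1$ and $L$ is orthogonal to all differences, then $\langle L,\alpha\otimes\gamma\rangle\langle N^0,\alpha\otimes\gamma\rangle=0$ for all roots $\alpha,\gamma$. A quadratic form vanishing on all roots of a type A system is zero on their span. So this product vanishes identically. The second factor does not, since $f$ is non-constant. Hence the first does. ∎

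**Corollary 4.5.** *For every prime $D$, the walls span $Y$ and cannot be divided between two nonzero complementary subspaces. The differences of $\operatorname{ct}$ lie in no proper subspace of the form $X_1\otimes Y$ or $X\otimes Y_1$. In particular $X=(\mathsf Z(D)_2/Y)^*$.*

*Proof.* For paths use Lemma 4.3, and for $r=1$ use Lemma 4.2(a). For the other cycles, $t$ is a wall and the real walls reduce modulo $t$ to the irreducible system $A_{r-1}$. Some $|K_{jj'}|\geq2$, so $t$ lies in the span of the real walls. This gives the first statement. The second follows from Lemmas 4.1, 4.2 and 4.4(c). ∎

## 5. The ring determines the normal form

For a multiset $\mathbf D=\{D_a\}$ of primes, put $\mathsf Z(\mathbf D)=\bigotimes\mathsf Z(D_a)$, $U=\prod U_a$, $Y=\bigoplus Y_a$ and $M=\prod M_a$.

**Proposition 5.1.** *If a graded algebra isomorphism $\mathsf Z(\mathbf D)\to\mathsf Z(\mathbf D')$ maps $Y$ onto $Y'$, then $\mathbf D=\mathbf D'$.*

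*Proof.* The walls of a tensor product are the walls of its factors. By Corollary 4.5, the $Y_a$ are the spans of the irreducible components of the set of walls. The factor $\mathsf Z(D_a)$ is the quotient of $\mathsf Z(\mathbf D)$ by the radical of the ideal generated by the other $Y_b$. So we may assume that we have single primes $D$ and $D'$.

The isomorphism gives a bijection $M\to M'$ and linear isomorphisms $\psi:Y\to Y'$ and $\phi:X\to X'$. These preserve walls, classes, relations, gaps and edges, and $\phi\otimes\psi$ preserves differences of $\operatorname{ct}$. If both data are cycles, then $e=e'$ and $r=r'$ by dimension.

*A normalisation.* Suppose that both data are paths, or that both are cycles with $r\geq2$ and $\psi(t)\in\mathbb Ct$. Modulo $t$, the map $\psi$ permutes the root lines of $A_{r-1}$, so it is a scalar times a permutation. Renumber the components and compose with a rescaling given by the grading, so that $\psi$ is the identity modulo $t$. Then $\psi$ takes each wall $\gamma_{jj'k}$ exactly to some $\gamma_{jj'k'}$. Hence $\phi(\Phi)=\Phi'$.

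**Claim.** *If both data are cycles with $r\geq2$, $\psi(t)\in\mathbb Ct$ and $\phi(\delta)\in\mathbb C\delta$, then $D\cong D'$.*

By Lemma 4.4(c), $\phi$ induces an automorphism of the root system $A_{e-1}$, which is $\pm$ a permutation. So after permuting columns, corresponding multipartitions satisfy $N'=\pm N+L$ for a fixed integer matrix $L$.

The value of $\operatorname{ct}$ modulo $t$ is equivalent to the tuple $(\beta_j)$. The number of such tuples above a given $N$ is $\binom{\omega+r-1}{r-1}$. Therefore the bijection preserves $\omega$, and $n=n'$. By (4.1), $\langle L,N\rangle$ is constant on $M$. By Lemma 4.4(d), $L_{jc}=u_j+u'_c$ for integers $u_j,u'_c$.

Now $N_j\in\mathbb Z^e/\mathbb Z(1,\dots,1)$ is the finite part of the level one weight $\Lambda_{s_j}-\beta_j$. The maps $z\mapsto\pm\tau z+u'$, with $\tau$ a permutation, give the action of $W\rtimes\operatorname{Aut}\Gamma$ on level one weights modulo $\delta$. So after a graph automorphism there is $g\in W$ with
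$$\Lambda_{s'_j}-\beta_j'\equiv g(\Lambda_{s_j}-\beta_j)\pmod\delta\qquad\text{for all }j.$$
Hence $s'_j\equiv s_j$ and $\Lambda-\beta'\equiv g(\Lambda-\beta)$. Both $\Lambda-\beta$ and $\Lambda-\beta'$ are dominant, so $\beta'\equiv\beta\pmod\delta$. As $n=n'$, we get $\beta'=\beta$. This proves the Claim.

Up to exchanging $D$ and $D'$, there are five cases.

**Case 1: $n\geq2$.** By Lemmas 4.1 and 4.2, $t$ is the only wall with a nontrivial class that is not a hypersimplex. So $n'\geq2$ and $\psi(t)\in\mathbb Ct$.

If $r=1$, then $|M|$ is the number of $e$-partitions of $n$, which determines $n$. If $r\geq2$, then $\delta,2\delta\in\Phi$. The only $\alpha$ with $\alpha,2\alpha\in\Phi'$ are multiples of $\delta$. So the Claim applies.

**Case 2: both data are paths.** By Lemma 4.3, $\phi$ is $\pm$ a permutation of the columns. After this permutation, $N'=\pm N+L$ with $L$ fixed. Every entry of $N$ takes both values $0$ and $1$, so $N'$ is $N$ or its complement. Complementing the matrix and reversing its columns corresponds to reflecting the path. The row sums determine $w$, and the sorted column sums then determine $v$. So $D\cong D'$.

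**Case 3: $n=1$ and $D'$ is a path.** Then $D'$ has level $r+1$. It has $\binom{r+1}2$ walls and no four are coplanar. Among any three coplanar walls, one gap is the sum of the other two.

By Lemma 4.4(b), $v^0=0$. By Lemma 4.4(a), $D$ has $1+\binom r2+z$ walls, where $z$ is the number of pairs of incongruent charges. So $z=r-1$, which forces $\Lambda=(r-1)\Lambda_0+\Lambda_g$ up to rotation, with $0<g<e$. There are then three coplanar walls with gaps $g$, $e-g$ and $e-2$. Hence $g\in\{1,e-1\}$, and $D$ is not prime. So this case does not occur.

**Case 4: $n=n'=1$ and $\psi(t)=\zeta t$.** The map $\zeta\phi$ takes the root subsystems of Lemma 4.2(b) for $D$ onto those for $D'$. So the quadratic form $(\zeta\phi\alpha,\zeta\phi\alpha)-(\alpha,\alpha)$ vanishes on each of their hyperplanes. If there are three distinct hyperplanes, the form is zero. Then $\phi$ preserves the radical $\mathbb C\delta$ of the Cartan form, and the Claim applies.

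Suppose there are at most two hyperplanes. Then at most two pairs (charge mod $e$, partition) occur as components of multipartitions of residue content $\beta-\delta$. There are two possibilities.

- If $v^0=0$, then $\Lambda=a\Lambda_0+a'\Lambda_g$ up to rotation. There are $r$ nontrivial $t$-classes, $a$ for one hyperplane and $a'$ for the other. The nonzero gaps of real walls are $g$ and $e-g$. These numbers determine $D$.
- If $v^0\neq0$, some component takes two values, so all charges are congruent. By Lemma 4.3, every root supported on the support of $v^0$ is a difference of two values of some $\beta_j$. So this support is one vertex. Thus $\Lambda=r\Lambda_0$ and $\beta=\delta+k\alpha_0$ with $1\le k\le r/2$, up to rotation. There are $r\binom rk>r$ nontrivial $t$-classes, and this number determines $k$.

The same description applies to $D'$, so $D\cong D'$.

**Case 5: $n=n'=1$ and $\gamma=\psi^{-1}(t)$ is a real wall.** We show that, up to isomorphism,
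$$\Lambda=\Lambda_1+\Lambda_{-1}+(r-2)\Lambda_s,\quad s\in\{0,1\},\qquad \beta\in\{\delta,\ 2\delta-\alpha_0\}.\tag{5.1}$$
The gap of $\gamma$ is $e-2$. So we may assume $s_1=1$, $s_2=e-1$, $\gamma=b_1-b_2$, and $0\le s_j<e$ for all $j$.

Modulo $\gamma$, the other walls give exactly $\binom r2$ lines, because this is true for $D'$ modulo $t$. Thus
$$\binom r2=1+\sum_{j\geq3}|K_{j1}\cup K_{j2}|+\sum_{3\le j<j'}|K_{jj'}|.$$
By Lemma 4.4(a), the terms of the first sum are at least $2$ and those of the second are at least $1$. So equality holds in every term.

It follows that $s_3=\dots=s_r=:s$. If $1<s<e-1$, then $K_{31}\cup K_{32}\supset\{-1,0,1\}$, which is impossible. This gives the stated form of $\Lambda$, up to reflection.

Suppose $v^0\ne0$. By Lemma 4.4(b), its support is a single path containing $s_1,s_2$ and no other $s_j$. We show that this path has $e-1$ vertices, with $s_1,s_2$ at its ends. Dominance then forces $v^0=1$ along it, which gives (5.1).

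If $r\geq3$, the path contains $\pm1$ and not $s$. So $s=0$ and the path is $[1,e-1]$.

If $r=2$, relabel so that the path is $[1,\ell]$ and $s_1,s_2\in[1,\ell]$. Put $g=|s_1-s_2|\le e-2$. Then $f^0=N^0_1-N^0_2$ has entries in $\{0,\pm1\}$. For any $\lambda\in M$, the vector $f=N_1-N_2$ is congruent to $f^0$ modulo $2$, and $\|f\|^2=\|f^0\|^2+4(1-\omega)$. So $|f_c|\le2-\omega$ for all $c$. Hence $B_1-ke$ and $B_2$ are nested whenever $|k|\geq2$.

The walls are therefore exactly $t,\gamma_{1,2,0},\gamma_{1,2,\pm1}$, with gaps $e-2$, $g$ and $e\pm g$. Since $D'$ also has four walls, Lemma 4.4(a) shows that $v'^0\ne0$, so the same description applies to $D'$. The four lines split into harmonic pairs in only one way, namely $\{t,\gamma_{1,2,0}\}$ and $\{\gamma_{1,2,\pm1}\}$. Only the second pair contains a gap $\geq e$. So $\psi$ preserves the first pair. Thus $\gamma=\gamma_{1,2,0}$ and $g=e-2$, as required.

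This proves (5.1), and by symmetry it also holds for $D'$. The number of walls of gap zero is $\binom{r-2}2$ if $s=0$ and $\binom{r-1}2$ if $s=1$. So it determines $\Lambda$. By Lemma 4.4(a,b), there is a wall of gap $\ge e$ exactly when $\beta\ne\delta$. Hence $D\cong D'$. ∎

## 6. Hochschild cohomology in the lowest degree

Let $B$ be $T(\mathbf D)$ or $A(\mathbf D)$, and let $\tilde B$ be its deformation over $\mathbb C[U]$ from (K2).

**Lemma 6.1.** *$Z(\tilde B)=\mathsf Z(\mathbf D)$. This ring is free over $\mathbb C[U]$ and reduces to $Z(B)$ at the origin. Its formation as a centre commutes with pullback along linear maps to $U$, and with completion.*

*Proof.* By (K5), a homogeneous basis of $Z(B)$ lifts to polynomials $z_l$ in the $P_{i,m}$. After any such base change, the lowest-order term in the base variables of a central element has coefficients in $Z(B)$. Subtracting multiples of the $z_l$ and repeating shows that the $z_l$ form a basis of the centre.

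Over $\mathbb C(U)$ the cell modules have distinct central characters, so the cellular algebra is split semisimple. Hence these characters embed $Z(\tilde B)$ in $\mathbb C[U]^M$, with image $\mathsf Z(\mathbf D)$. ∎

Write $HH^i(B)_j$ for the classes that raise internal degree by $j$. The first-order part of $\tilde B$ defines the Kodaira–Spencer map $\mathrm{KS}:U\to HH^2(B)_{-2}$.

**Proposition 6.2.** *Let $B=T(\mathbf D)$, or let $B=A(\mathbf D)$ with all $w_i\le1$. Then $HH^2(B)_j=0$ for $j<-2$, and $\mathrm{KS}$ is an isomorphism.*

*Proof.* We first show that
$$HH^1(B)_{<0}=0,\qquad HH^2(B)_{<-2}=0,\qquad\dim HH^2(B)_{-2}\le\dim U.\tag{6.1}$$
The centres are non-negatively graded with degree zero part $\mathbb C$. So by the Künneth formula it suffices to treat one prime $D$.

*Schur blocks.* Let $T=T(D)$. The $i$-th term of the Koszul bimodule resolution is generated in degree $i$. So $HH^i(T)_j=0$ for $j<-i$, and $HH^i(T)_{-i}$ is the degree $i$ part of the graded centre of the Koszul dual $T^!$ (compare [BLPPW]). Simple modules of a quasi-hereditary algebra have no self-extensions, so $HH^1(T)_{-1}=0$. It remains to bound $\dim Z(T^!)_2$.

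If $r\geq2$, then by (K4) and (K5) this space is spanned by the $r$ linear power sums of the dual block. That suffices for a cycle. For a path, $\omega$ vanishes on the block, hence on the dual block. By (2.1), some residue is absent from the dominant conjugate of the dual block. So (K3) and (K5) give the bound $r-1$.

If $r=1$, then by (K6) $T^!$ is graded Morita equivalent to $(S^!)^{\otimes n}\rtimes\mathfrak S_n$, formed with the Koszul sign rule. Multiplying by the idempotent of the faithful projective module in each factor embeds its centre in that of $(\mathbb C[x]/(x^e))\wr\mathfrak S_n$. If $\sum a_\sigma\sigma$ is central there, with each $a_\sigma$ linear, then $a_\sigma(x_i-x_{\sigma i})=0$ for all $i$. Since $e\geq3$, this forces $a_\sigma=0$ for $\sigma\ne1$. So the element is a multiple of $\sum x_i$, and the bound is $1$.

*Hecke blocks.* The eigenvalues $q,-1$ are distinct, and so are the $Q_j$. By [GGOR, Prop. 5.9], the KZ functor is therefore bijective on morphisms into standardly filtered modules. In particular the characteristic tilting module $L$ of $T$ satisfies $L\cong\operatorname{Hom}_A(\varepsilon T,\varepsilon L)$. So $L$ has dominant dimension at least $2$.

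For a quasi-hereditary algebra with a duality and dominant dimension at least $2$, the dominant dimension is twice that of the characteristic tilting module [FK, Thm. 4.3]. So $T$ has dominant dimension at least $4$. By Müller's criterion (see [FHK, §2]), $\operatorname{Ext}^i_A(\varepsilon T,\varepsilon T)=0$ for $i=1,2$.

Computing $\operatorname{RHom}_{A\otimes T^{\rm op}}(\varepsilon T,\varepsilon T)$ in two ways gives a graded spectral sequence
$$HH^a\big(T,\operatorname{Ext}_A^i(\varepsilon T,\varepsilon T)\big)\Rightarrow HH^{a+i}(A).$$
Hence $HH^i(A)\cong HH^i(T)$ for $i\le2$, as in [FM]. This proves (6.1).

It remains to show that $\mathrm{KS}$ is injective. Suppose $\mathrm{KS}(u)=0$. The successive obstructions to trivialising $\tilde B$ along the line $\mathbb Cu$ lie in $HH^2(B)_{-2k}$ with $k\ge2$, so they vanish. Since $Z(B)$ is local, all the $\chi_\lambda$ then agree on this line. By Corollary 4.5, $u=0$. ∎

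## 7. Derived invariance of the ring

**Proposition 7.1.** *Let $B$ be as in Proposition 6.2, and let $B'$ be any $T(\mathbf D')$ or $A(\mathbf D')$. If $B$ and $B'$ are derived equivalent, there is a graded isomorphism $\mathsf Z(\mathbf D)\cong\mathsf Z(\mathbf D')$ taking $Y$ onto $Y'$.*

*Proof.* Let $R=\mathbb C[[U']]$, with maximal ideal $\mathfrak m$. Choose a tilting complex over $B'$ with endomorphism algebra $B$. By Rickard's lifting theorem [Ri], it lifts uniquely to a tilting complex over the completion of $\tilde B'$. The endomorphism algebra $\mathcal B$ of the lift is $R$-free with reduction $B$.

Letting central elements act on the tilting complex identifies the centres, compatibly with reduction. So by Lemma 6.1,
$$\mathcal Z:=Z(\mathcal B)\cong R\otimes_{\mathbb C[U']}\mathsf Z(\mathbf D')\subset R^{M'},\qquad \mathcal Z/\mathfrak m\mathcal Z=Z(B).$$

The first-order part of $\mathcal B$ is a linear map $U'\to HH^2(B)$. Take its component of degree $-2$ and apply $\mathrm{KS}^{-1}$. This defines a linear map $\kappa:U'\to U$.

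**Step 1: $\mathcal B$ degenerates to $\kappa^*\tilde B$.** Write the products of $\mathcal B$ and $\kappa^*\tilde B$ as $\sum\mu_k$ and $\sum\nu_k$. Here $\mu_k,\nu_k$, for $k\geq1$, are normalised $2$-cochains on $B$ with coefficients in $\operatorname{Sym}^kY'$, and $\nu_k$ has internal degree $-2k$.

We arrange inductively that $\mu_k-\nu_k$ has only components of internal degree $>-2k$. If this holds in lower orders, associativity shows that the part of $\mu_k-\nu_k$ of degree $\le-2k$ is a cocycle. It is a coboundary by Proposition 6.2 and, for $k=1$, by the definition of $\kappa$. So a change of $R$-basis of order $k$ removes it. These changes converge $\mathfrak m$-adically.

Give $B_i\otimes\operatorname{Sym}^kY'$ total degree $i+2k$. For $z\neq0$ in $\mathcal B$ or $R$, let $\operatorname{ord}z$ be the least total degree occurring in $z$. This defines a multiplicative filtration, and $\operatorname{gr}\mathcal B=\kappa^*\tilde B$.

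**Step 2: $\operatorname{gr}\mathcal Z=\kappa^*\mathsf Z(\mathbf D)$.** The inclusion $\subset$ follows from Lemma 6.1. For the converse, use induction on the degree $j$. It suffices to lift each $z\in Z(B)_j$ to an element of $\mathcal Z$ of order at least $j$.

Take any central lift. If its order is less than $j$, its leading term lies in $Y'\cdot\kappa^*\mathsf Z(\mathbf D)$. By induction this is the leading term of an element of $\mathfrak m\mathcal Z$, which we subtract. After finitely many steps we have the required lift.

Consequently $\mathcal Z$ has an $R$-basis $z_1=1,z_2,\dots$ whose leading terms form a basis of $\kappa^*\mathsf Z(\mathbf D)$. For $l>1$ we have $\operatorname{ord}z_l\ge2$.

**Step 3: $\kappa$ is injective.** Let $\chi':\mathcal Z\to R$ be evaluation at an element of $M'$. Expanding $z^m$ in the basis $z_l$ gives
$$m\operatorname{ord}\chi'(z)\ge m\operatorname{ord}z-\max_l\operatorname{ord}z_l\qquad\text{for all }m.$$
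So $\chi'$ preserves the filtration. The map $\operatorname{gr}\chi'$ is a $\mathbb C[U']$-algebra map $\kappa^*\mathsf Z(\mathbf D)\to\mathbb C[U']$. It equals $\kappa^*\chi_\lambda$ for some $\lambda\in M$, because every prime ideal of $\mathsf Z(\mathbf D)$ contains some $\ker\chi_\lambda$.

Therefore, for any $z\in\mathcal Z$ and any two evaluations, the linear term of $\chi'_1(z)-\chi'_2(z)$ lies in $\kappa^*Y$. These linear terms span $Y'$, by Corollary 4.5 for $\mathbf D'$. Hence $\kappa$ is injective.

**Step 4: $\kappa$ is bijective.** Suppose that $B'=A(\mathbf D')$ and some $w'_i\geq2$. Choose two components with that charge, and let $u\in U'$ have $b_j=1$, $b_{j'}=-1$ and all other coordinates zero. The cyclotomic polynomials are constant to first order along $u$, so $\tilde B'$ is trivial to first order along $u$. By uniqueness of the lifted tilting complex, so is $\mathcal B$. Then $\kappa(u)=0$, contradicting Step 3.

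Thus $B'$ also satisfies the hypothesis of Proposition 6.2. Exchanging $B$ and $B'$ gives $\dim U\le\dim U'$, so $\kappa$ is bijective.

**Step 5: the isomorphism.** For $z\in\mathcal Z$, the trace of multiplication by $z$ is $\sum_{\chi'}\chi'(z)$. Computing this trace in the basis $z_l$ and taking the terms of degree $\operatorname{ord}z$ gives
$$\sum_{\chi'}\operatorname{gr}\chi'=\sum_{\lambda\in M}\kappa^*\chi_\lambda.$$
The $\kappa^*\chi_\lambda$ are distinct, hence linearly independent. So each occurs among the $\operatorname{gr}\chi'$.

It follows that the $\operatorname{gr}\chi'$ are jointly injective on $\operatorname{gr}\mathcal Z$. Equivalently, $\operatorname{ord}z=\min_{\chi'}\operatorname{ord}\chi'(z)$ for all $z$. Our filtration is therefore the one induced from $R^{M'}$, whose associated graded ring is $\mathsf Z(\mathbf D')$. By Step 2, $\kappa^*\mathsf Z(\mathbf D)\cong\mathsf Z(\mathbf D')$ as graded $\mathbb C[U']$-algebras. ∎

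**Proof of Theorems A and B.** Blocks with the same normal form are derived equivalent by Proposition 3.1. For the converses, use Proposition 3.1 to replace the blocks by $T(\mathbf D),T(\mathbf D')$ or by $A(\mathbf D),A(\mathbf D')$. If the parameters of a block are distinct, its normal form has all $w_i\le1$. Propositions 7.1 and 5.1 now give $\mathbf D=\mathbf D'$. ∎

**Proof of Corollary C.** By (2.1), steps 1 and 2 attach a single cycle datum to each block. The stated condition says that these two data are isomorphic, so it implies derived equivalence.

Conversely, derived equivalent blocks have the same normal form by Theorem B. So either both data are prime and isomorphic, or neither is prime. In the second case both equal $(\Lambda,\delta)$. ∎
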